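# Closures of permutation groups in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the 2-closure of an arbitrary permutation group of degree $n$ can be computed in deterministic polynomial time, and its $k$-closure in time $n^{O(k)}$. The proof uses the classification of finite simple groups.

## 1. Introduction

Let $G\le \mathrm{Sym}(\Omega)$ and $n=|\Omega|$. Wielandt's *$k$-closure* $G^{(k)}$ is the largest subgroup of $\mathrm{Sym}(\Omega)$ with the same orbits as $G$ on $\Omega^k$. The *2-closure problem*, studied since Ponomarenko's paper [Po], asks for generators of $G^{(2)}$, given generators of $G$. It was the stated motivation for Skresanov's description of the 2-closures of rank 3 groups [S1].

Polynomial-time algorithms for the 2-closure are known for:

- nilpotent groups [Po];
- groups of odd order [EP];
- $\frac32$-transitive groups [VC];
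- supersolvable groups [PV1];
- rank 3 groups [S2].

The 3-closure of a solvable group can also be found in polynomial time [PV2], and [PSV] controls the composition factors of $k$-closures for $k\ge4$. For general groups the best bounds were quasipolynomial and came from graph isomorphism ([Ba]; see also the preprint [HJ]). To my knowledge, the 2-closure problem was open even for solvable groups and for primitive groups. We solve it for all groups.

**Theorem.** *There is a deterministic algorithm which, given generators of any $G\le\mathrm{Sym}(\Omega)$ and an integer $k\ge2$, computes generators of $G^{(k)}$ in time $n^{O(k)}$.*

In particular, one can decide in polynomial time whether a group is 2-closed. One can also compute the automorphism group of a schurian coherent configuration from any group that defines it.

Most earlier algorithms embed the closure in a group with restricted composition factors and then apply Luks's method [Lu]. We instead look for a single element of $G^{(k)}\setminus G$. Section 3 shows, by a variant of Luks's recursion, that such an element can be found if $O(\log n)$ bits of advice along each branch of a block tree describe it up to solvable cosets. Different branches may use different advice. Sections 4–6 show that an element with such a description always exists.

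## 2. Preliminaries

Logarithms are to base 2, and implied constants are absolute. A *solvable coset* is a set $R\sigma$ with $R$ a solvable group. *Semisimple* means a direct product of nonabelian simple groups.

### 2.1. Algorithms

The following tasks take deterministic polynomial time.

- The standard computations in permutation groups and their quotients: orbits, blocks, pointwise stabilizers and transporters, kernels, preimages, normal closures, chief series, socles, components and Fitting subgroups [Se, KL].
- Finding, conjugating and normalizing Sylow subgroups [K1, K2].
- Finding the natural representation of a simple alternating or classical group, and hence its automorphisms and isomorphisms [K1].
- Finding composition factors and isomorphisms of $\mathbb F_p$-modules, in time polynomial in $p$ and the dimension [Ro].
- Finding the elements of a solvable coset of permutations that normalize a given permutation group [LM]. The version for a coset of $R$ follows from the version for groups, applied to $R\wr C_2$.

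We say that an object can be **guessed with $t$ bits** if a fixed deterministic polynomial-time algorithm produces it from the data already available and a suitable string of $O(t)$ bits. The string may depend on objects that the algorithm does not know.

### 2.2. Group theory

Groups $G\le H$ are *2-equivalent* if $H\le G^{(2)}$. They then have the same orbits and the same blocks. If $B_1\subset B_2$ are blocks, the stabilizers of $B_2$ in $G$ and $H$ induce 2-equivalent groups on the translates of $B_1$ inside $B_2$.

We use the O'Nan–Scott theorem and Scott's lemma: a subdirect subgroup of $T^k$, with $T$ nonabelian simple, is a product of diagonal subgroups (*strips*) with disjoint supports. We also use standard consequences of the classification. Such a $T$ is 2-generated, $\mathrm{Out}(T)$ is solvable of order at most $\log|T|$, and the Schur multiplier has order less than $|T|$. A 4-transitive group of degree $m>24$ contains $\mathrm{Alt}(m)$.

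The remaining quoted results are these.

**(Q1)** ([PS, Theorem 2] and [LPS, Theorem 1], with the classification of 2-transitive groups.) Let $P\le E$ be 2-equivalent primitive groups with different socles. Then $E$ preserves a decomposition of the domain as $\Delta^\ell$, $\ell\ge1$. The primitive groups $P_1\le J$ induced by $P$ and $E$ on one coordinate satisfy one of the following:

1. $|\Delta|$ is bounded by an absolute constant.
2. $J\ge\mathrm{Alt}(\Delta)$, while $P_1$ is 2-transitive and does not contain $\mathrm{Alt}(\Delta)$.
3. The socles are $G_2(q)<\Omega_7(q)$ or $\Omega_7(q)<P\Omega_8^+(q)$. The larger group is in its subspace action of degree $q^3(q^3-1)/2$ or $q^3(q^4-1)/(2,q-1)$, respectively.

We include $|\Delta|\le 24$ in case 1.

**(Q2)** [Ca] If $m$ is large and $J\le\mathrm{Sym}(m)$ is primitive with $J\not\ge\mathrm{Alt}(m)$, then almost all subsets have trivial stabilizer. In particular, some subset of size different from $m/2$ does, and $|J|\le2^m$.

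**(Q3)** [HLM] A primitive group $X$ of degree $b$ has a base of size at most $2\log|X|/\log b+24$.

**(Q4)** [LS, §2] There is a constant $c_0$ with the following property. Let $U$ be a faithful irreducible $\mathbb F_p$-module for a quasisimple group of order greater than $|U|^{c_0}$. Then the group is $\mathrm{Alt}(m)$ on its fully deleted permutation module, or one of $SL$, $Sp$, $SU$, $\Omega$ on its natural module.

**(Q5)** A solvable group of degree $m$ has order at most $24^{m/3}$ [Di]. If it is primitive, its order is at most $m^4$ [Pa, Wo].

Fix a sufficiently large constant $m_0$. In particular, we require that (Q2) holds for $m\ge m_0$, and that the groups $J$ in cases 1 and 3 of (Q1) have no section $\mathrm{Alt}(m_0-1)$. Call a group **small** if it has no section $\mathrm{Alt}(m_0)$. Small groups are closed under sections and extensions. A simple group that is not small is **large**. It is then alternating, or classical of large dimension.

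Let $\mu(T)$ be the minimal degree of a faithful action of a nonabelian simple group $T$. If $T$ is small, then $|\mathrm{Aut}(T)|\le\mu(T)^{O(1)}$.

**Lemma 1.** *In the situation of (Q1), with $b=|\Delta|^\ell$:*

(a) *In case 2, $\mathrm{Soc}(E)=\mathrm{Alt}(\Delta)^\ell$.*

(b) *Given $P$, the decomposition can be guessed with $\log b$ bits.*

(c) *If $\mathrm{Soc}(E)$ is small, so is $\mathrm{Soc}(P)$.*

(d) *If $\mathrm{Soc}(E)$ has a section $\mathrm{Alt}(m_0-1)$, then case 2 holds.*

*Proof.* Since $|\Delta|^\ell$ does not divide $\ell!$, the group $P$ meets the base group $J^\ell$ nontrivially. This intersection is transitive, and so is $E\cap J^\ell$. This gives (d).

In case 2 the solvable residual of $E\cap J^\ell$ is a transitive product of strips. In case 3 the same holds for $P\cap J^\ell$. A strip of length at least two would be a transitive simple subgroup of a wreath product in product action. By [BPS] this happens only for $\mathrm{Alt}(6)$, $M_{12}$, $Sp_4(2^a)$ and $P\Omega_8^+(q)$. This proves (a), and shows that $\mathrm{Soc}(P)=\mathrm{Soc}(P_1)^\ell$ in case 3.

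For (b), in case 3 the simple factors of $\mathrm{Soc}(P)$ give the decomposition. In the other cases the Hamming graph is a union of boundedly many orbitals, which we guess.

For (c), if $\mathrm{Soc}(E)$ is small, then $J$ is small by (a). So $P$ has a nontrivial small normal subgroup, and its socle is small. ∎

### 2.3. Rigid actions

Let $T$ be large. We attach two sets to it.

- $\Xi(T)$ is the set of letters if $T$ is alternating, the set of points and hyperplanes if $T$ is linear, and the set of singular points otherwise.
- $\mathcal K(T)$ is the set of 3-cycles or of long root elements.

The group $\mathrm{Aut}(T)$ acts on both sets, and both have size $\mu(T)^{O(1)}$. The set $\mathcal K(T)$ generates $T$. An automorphism that fixes a $T$-orbit in $\Xi(T)$ pointwise is trivial.

For $F=T_1\times\dots\times T_s\cong T^s$, put
$$\Xi(F)=\bigsqcup_i\Xi(T_i),\qquad w(F)=s\log|\Xi(T)|.$$
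A group $P$ acts **rigidly** on $F$ if some union of at most two $P$-orbits on $\Xi(F)$ contains a $T_i$-orbit in $\Xi(T_i)$ for every $i$.

**Lemma 2.** *Let $P$ act rigidly on $F$, and let a subgroup $P_0$ of index $r$ also act on a group $F'$. Then there are at most $|\Xi(F)|^{2r}$ $P_0$-isomorphisms $F\to F'$. Each can be guessed with $r\log|\Xi(F)|$ bits.*

*Proof.* The union in the definition consists of at most $2r$ orbits of $P_0$. The images of their representatives determine the map on the union, and hence the isomorphism. A pointwise transporter computation recovers it. ∎

## 3. Searching with advice

Build a tree for $G$ as follows. The root is $\Omega$, and its children are the $G$-orbits. Below each orbit, take an unrefinable chain of block systems that ends in singletons. Write $\mathrm{ch}(u)$ for the set of children of $u$.

For every internal node $u$ other than the root, $G_u$ is primitive on $\mathrm{ch}(u)$. The tree has depth at most $1+\log n$, and $\prod|\mathrm{ch}(u)|\le n^2$ along each branch. The group $G^{(2)}$ preserves the tree.

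A *decoder* is a polynomial-time algorithm. Its input consists of $G$, the tree, two nodes $u,v$, and one bit string for each node on the path from the root to $u$. It either fails or returns a solvable coset of bijections $\mathrm{ch}(u)\to\mathrm{ch}(v)$.

A **certificate** for a tree automorphism $h$ assigns a string to every internal node, subject to two conditions:

- The total length of the strings along any branch is at most $c\log n$.
- For every internal $u$, the decoder, given $u$, $u^h$ and these strings, returns a coset containing $h|_{\mathrm{ch}(u)}$.

**Proposition 3.** *There are a constant $c$ and a decoder such that, whenever $G<H\le G^{(2)}$, some element of $H\setminus G$ has a certificate.*

**Proposition 4.** *Fix $c$ and a decoder. In time $n^{O(k)}$ one can compute a possibly empty coset inside $G^{(k)}$ that contains every element of $G^{(k)}$ having a certificate.*

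These two propositions imply the Theorem. Compute the coset. If it lies in $G$, then $G=G^{(k)}$ by Proposition 3. Otherwise, adjoin to $G$ an element of the coset that lies outside $G$, and repeat. The closure is unchanged and $|G|$ at least doubles, so there are $O(n\log n)$ rounds.

*Proof of Proposition 4.* Colour $\Omega^k$ by the $G$-orbits. We define two mutually recursive procedures.

**Search** receives:

- a coset $\mathcal C$ of tree automorphisms;
- nodes $u_1,\dots,u_k$ such that all elements of $\mathcal C$ send $u_i$ to the same node $v_i$;
- for each $i$, strings for the proper ancestors of $u_i$.

It returns a possibly empty subcoset of $\mathcal C$ whose elements preserve colours on $W=u_1\times\dots\times u_k$.

All elements of $\mathcal C$ map $W$ onto the same set. Hence those that preserve colours on $W$ form a coset, if there are any. We may therefore *join* several valid outputs, that is, take the smallest coset containing them, and obtain another valid output. The join of cosets $K_j\sigma_j$ is $\langle K_j,\sigma_j\sigma_1^{-1}: j\rangle\sigma_1$.

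If all the $u_i$ are leaves, Search compares two colours and returns $\mathcal C$ or $\varnothing$. Otherwise let $u$ be the first non-leaf among the $u_i$. Search runs the decoder on every string for $u$ that keeps this path within the budget $c\log n$. For each resulting coset $R\sigma$ it calls $\mathrm{Split}(\mathcal C,R\sigma,\mathrm{ch}(u))$. It returns the join of the results.

**Split**$(\mathcal C,R\sigma,X)$ receives an $R$-invariant set $X\subseteq\mathrm{ch}(u)$. It returns a subcoset of
$$\{g\in\mathcal C:\ X^g=X^\sigma,\ g\text{ preserves colours on }W_X\},$$
where $W_X$ is obtained from $W$ by replacing the factor $u$ with the union of the nodes in $X$. This set is again empty or a coset. There are three cases.

- If $X=\{u'\}$, restrict $\mathcal C$ to the elements sending $u'$ to $u'^\sigma$. Then call Search with $u'$ in place of $u$.
- If $R$ is intransitive on $X$, process its orbits in turn. Each call receives the coset returned by the previous one.
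- Otherwise, let $R_0$ be the kernel of $R$ on a maximal block system of $X$. Call $\mathrm{Split}(\mathcal C,R_0\tau\sigma,X)$ for each coset $R_0\tau\subseteq R$, and return the join.

Start with the full automorphism group of the tree and with every $u_i$ equal to the root. The output lies in $G^{(k)}$.

Let $h\in G^{(k)}$ have a certificate. By induction, a call to Search retains $h$ whenever $h\in\mathcal C$ and the recorded strings are those of the certificate. The same holds for Split if, in addition, $h|_{\mathrm{ch}(u)}\in R\sigma$. Thus the output contains $h$.

By (Q5) and induction, Split on $X$ makes at most $|X|^5$ calls to Search. Indeed, for a system of $m$ blocks the count is at most $m^4\cdot m\,(|X|/m)^5$.

With remaining budget $L$, the choices of strings along a path of length $d$ contribute a factor of at most $2^d4^L$, because $\sum_j2^j4^{L-j}\le2\cdot4^L$. So each of the $k$ coordinates contributes a factor $n^{O(1)}$ to the number of calls. ∎

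The rest of the paper proves Proposition 3.

## 4. Primitive linear groups

In this section $V=\mathbb F_p^d$ and $\nu=\log|V|$. Algorithms run in time $|V|^{O(1)}$, so we may assume that $|V|$ is large. A linear group is *primitive* if it is irreducible and preserves no nontrivial direct sum decomposition.

We recall the standard structure of a primitive group $X\le GL(V)$. Its normal subgroups act homogeneously. Let $Z$ be a maximal abelian normal subgroup. Then $Z$ is cyclic and spans a field, and $|X:C_X(Z)|\le d$.

Let $L$ be the product of the components $S_1,\dots,S_t$ of $X$. The generalized Fitting subgroup of $C_X(Z)$ is a central product $ZRL$. Here $R$ is a product of extraspecial groups for distinct primes, and $|R|\le d^3$. An absolutely irreducible module for a central product is a tensor product of modules for the factors, so $t\le\log d$.

The group $ZR$ has $2^{O(\log^2\nu)}$ automorphisms that fix $Z$ pointwise, and $|\mathrm{Out}(S_i)|\le\nu^2$. Since $ZRL$ contains its centralizer in $X$,
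$$|X:ZL|\le2^{O(\log^2\nu)}.\tag{1}$$
In particular, the Fitting subgroup of $X$ has order $|V|^{O(1)}$.

**Lemma 5.** *Let $X\le GL(V)$ be primitive, with $\gamma=\log|X|\ge1$. Then $X$ has $O(\log(2+\nu/\gamma))$ elements whose common centralizer in $\mathrm{End}(V)$ has at most $|V|$ elements.*

*Proof.* Let $X_0$ be the product of $Z$ and those components whose simple quotient has order at least $\nu$. It is normal, and by (1) it has index $2^{O(\log^2\nu)}$.

The group $X_0$ is 4-generated. Indeed, $S^{|S|}$ is 3-generated for nonabelian simple $S$: the triples extending a fixed generating pair are pairwise inequivalent under $\mathrm{Aut}(S)$.

Refine a chief series from $X_0$ to $X$ to a composition series. Write $[M]$ for the $\mathbb F_p$-span of a term $M$. Two consecutive terms $M<M'$ are both normal in some normal subgroup $N$ of $X$. By Clifford's theorem, $[M]$ is semisimple and $N$ permutes its simple components transitively. Consequently
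$$\dim[M]\cdot\dim\mathrm{End}_M(V)=d^2.\tag{2}$$

Suppose $[M']\ne[M]$. Each simple component of $[M]$ acts nontrivially on the left of the $N$-invariant bimodule $[M']/[M]$. A nonzero bimodule over two isomorphic finite simple algebras is at least as large as either of them. Therefore $\dim[M']\ge2\dim[M]$.

Start with generators of $X_0$. Whenever the span grows, add two generators of $M'/M$. Stop once the span has dimension at least $d$, which happens because $X$ is irreducible. By (2), the centralizer then has dimension at most $d$.

Finally, $\log|[X_0]|\ge\max\{1,\gamma-O(\log^2\nu)\}$. Considering $\gamma\ge\sqrt\nu$ and $\gamma<\sqrt\nu$ separately, we see that the number of doublings is $O(\log(2+\nu/\gamma))$. ∎

**Definition.** Let $P\le J$ be subgroups of $\mathrm{Sym}(m)$ or $GL(V)$. A **$\beta$-envelope** of $(P,J)$ is a pair of groups $\tilde T\le J\le\hat J$ with $\tilde T\trianglelefteq\hat J$ and $|\hat J:\tilde T|\le\beta^{O(1)}$, such that one of the following holds:

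- $\tilde T=1$;
- $\tilde T$ is quasisimple, $T=\tilde T/Z(\tilde T)$ is large, $|Z(\tilde T)|$ and $|\Xi(T)|$ are at most $\beta^{O(1)}$, and $P$ acts rigidly on $T$.

**Proposition 6.** *Let $P\le J\le GL(V)$ be primitive groups with the same orbits on $V$. Given $P$, a $|V|$-envelope of $(P,J)$ can be guessed with $\nu$ bits.*

*Proof.* Apply (Q3) to $V\rtimes J$. Every $J$-orbit has size at most $|P|$, so
$$\log|P|\ge\frac{\log|J|}{2\log|J|/\nu+26}.\tag{3}$$
Fix a sufficiently large constant $c_1$.

**Case 1: $|J|\le|V|^{c_1}$.** We find an overgroup of $J$ of polynomial order.

*An overgroup of standard form.* Choose $X$ maximal among the subgroups of $GL(V)$ that contain $J$ and whose nonabelian composition factors have order at most $|J|$. Then $X$ is primitive. Use the notation above for $X$, and put $X^0=C_X(Z)$ and $M=ZRL$.

The algebra $\mathcal B=\mathrm{End}_M(V)$ is a matrix algebra over a field $\mathbb F$ containing $Z$. By the maximality of $X$ and $Z$, we have $Z=\mathbb F^\times$.

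By the Skolem–Noether theorem, $X^0$ induces inner automorphisms of $\mathcal B$. Let $Y$ be the group of all units of $\mathcal B$ that induce one of these automorphisms. Then $X$ normalizes $Y$, and $Y/Z$ is a quotient of $X^0$. Maximality gives $Y\le X$, so $Y\le C_X(M)=Z$. Thus $X^0$ centralizes $\mathcal B$.

By Galois descent, the fixed algebra of $X/X^0$ spans $\mathcal B$ over $\mathbb F$. This fixed algebra is the field $\mathrm{End}_X(V)$. Hence $\mathcal B=\mathbb F$, and $M$ is absolutely irreducible over $\mathbb F$.

Put $\hat J=N_{GL(V)}(M)$, $f=\log|\mathbb F|$ and $e=\dim_{\mathbb F}V$, so that $\nu=ef$. The components $S_i$ act on tensor factors of degrees $d_i$ with $\prod d_i\le e$. At most two of them have $d_i>e^{1/3}$, and these have order at most $|J|^2$. The others have order at most $|\mathbb F|^{e^{2/3}}$.

An automorphism of $M$ is determined by the images of a generator of $Z$, of $O(\log d)$ generators of $R$, and of two generators of each $S_i$. These images have $2^{O(\log|M|+\log^2\nu)}$ possibilities. Therefore
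$$\log|\hat J|=O\big(\log|J|+e^{3/4}f+\log^2\nu\big)=O(\nu).\tag{4}$$

*A conjugate of $\hat J$.* The group $M$ is a quotient of the direct product of $Z$, $R$ and the universal covers of the $S_i$. This product has polynomial order. Guess its isomorphism type, construct its multiplication table, and guess the appropriate irreducible $\mathbb F_p$-module. This gives a conjugate of $M$. Listing its automorphisms and solving for the intertwining matrices gives a conjugate $\hat J^{\,y}$, where $y\in GL(V)$ is still unknown.

*The field.* Guess $|\mathbb F|$ and the homomorphism $P\to\mathrm{Aut}(\mathbb F)$. There are at most $|P|$ such homomorphisms. The $(\mathbb F^\times\rtimes P)$-module $V$ is an irreducible quotient of the module induced from the known $P$-module $V$. Guess this composition factor, and one of its at most $|V|$ $P$-isomorphisms with $V$. We now know the primitive subgroup $P\mathbb F^\times$ of $\hat J$.

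*The conjugating matrix.* Let $\gamma=\log|P\mathbb F^\times|$. Then $\gamma=O(\nu)$ and $f=O(\gamma)$, and (3) gives $\log|J|=O(\gamma)$. Lemma 5 provides $r=O(\log(2+\nu/\gamma))$ elements of $P\mathbb F^\times$ whose centralizer has at most $|V|$ elements.

We have $r\gamma=O(\nu)$ and $r=O(\log 2e)$. So (4) gives $r\log|\hat J|=O(\nu)$. We can therefore guess these $r$ elements, together with their $y$-conjugates in $\hat J^{\,y}$. The resulting linear equations for $y$ have at most $|V|$ solutions. Guess $y$, and take the envelope $\hat J$ with $\tilde T=1$.

**Case 2: $|J|>|V|^{c_1}$.**

*Structure.* Let $L$ be the product of the components of $J$. Let $\mathbb K$ be the centre of $\mathrm{End}_L(V)$, and put $e=\dim_{\mathbb K}V$. Order the components by their tensor degrees $d_1\ge d_2\ge\cdots$ over $\mathbb K$. Then $\sum_{i\ge2}d_i^2\le e+e^{2/3}\log e\le3e$. So the components other than $\tilde T=S_1$ have total order at most $|V|^3$.

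By (1), $|\tilde T|\ge|V|^{c_1-O(1)}$. In particular $\tilde T\trianglelefteq J$. Since $c_1$ is large, (2) shows that the simple algebra $\mathcal B=\mathrm{End}_{\tilde T}(V)$ has at most $|V|^{1/100}$ elements.

Let $\mathbb F=Z(\mathcal B)$, and write $\mathrm{End}_{\mathcal B}(V)=\mathrm{End}_{\mathbb F}(U)$. By (Q4), $U$ is a natural module for $\tilde T$. The simple quotient $T$ is large, again because $c_1$ is large.

*Finding $\mathcal B$.* By (3), $|P|\ge|V|^{1/3}$. Let $Z_P$ be a maximal abelian normal subgroup of $P$. Let $N$ be the product of $C_{Z_P}(\mathcal B)$ and the components of $P$ that centralize $\mathcal B$. Then $N$ is normal in $P$ and can be guessed with $\nu$ bits. By (1),
$$|P:N|\le2^{O(\log^2\nu)}\,|\mathrm{Aut}(\mathcal B)|^3\le|V|^{1/12}.$$
Thus $|N|\ge|V|^{1/4}$, and (2) gives $|\mathrm{End}_N(V)|\le|V|^4$. Guess two ring generators of $\mathcal B$ inside $\mathrm{End}_N(V)$.

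*Finding $\tilde T$.* The projective points of $U$ correspond to the minimal $\mathcal B$-submodules of $V$. Hence $P$ and $J$ have the same orbits on these points.

If $\tilde T=SL(U)$, it is now known. Otherwise choose a point $z$ and a subgroup $R_z$ as follows:

- for $Sp$ and $SU$, the transvection subgroup with centre $z$;
- for $\Omega$, the group generated by the reflection in a nonsingular point $z$;
- for $\mathrm{Alt}(m)$, the group generated by a transposition with root $z$.

The group $R_z$ is described by a rank-one map and a subfield, so it can be guessed. Its $J$-conjugates are determined by their points, so they are exactly its $P$-conjugates. The group they generate has solvable residual $\tilde T$.

Take $\hat J=N_{GL(V)}(\tilde T)$. It is computed from $\mathcal B^\times$ and representatives of $\mathrm{Out}(T)$ by linear algebra, and $|\hat J:\tilde T|\le|\mathcal B|\,|\mathrm{Out}(T)|$.

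Rigidity follows from the equality of orbits on points. In the alternating case, $P$ is transitive on transpositions and hence on letters. ∎

**Lemma 7.** *Let $P\le J\le GL(V)$ be primitive. Then $J$ has a normal series with small or semisimple factors such that, given $P$, the intersection of any term with $P$ can be guessed with $\nu$ bits.*

*Proof.* Take $1\le Z\le ZL$ in $J$, and continue with a chief series. The cyclic group $Z\cap P$ lies in the Fitting subgroup of $P$, so we can guess a generator.

Every later term meets $P$ in a normal subgroup $N$ of index $m\le2^{O(\log^2\nu)}$. This $N$ contains every component of $P$ whose simple quotient has order greater than $m$. Guess the normal subgroup $N_0$ generated by these components and $N\cap Z_P$. By (1), $|P:N_0|\le2^{O(\log^3\nu)}$. So generators of $N/N_0$ take $O(\log^6\nu)$ further bits. ∎

## 5. Primitive permutation groups

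In this section $P\le E$ are 2-equivalent primitive groups of degree $b$, and $x\in E$. Only $P$ is known. We assume access to the following oracle, which is implemented in Section 6.

> **Oracle.** Let $F$ be a direct power of a large simple group. Let $\varphi:E\to\mathrm{Aut}(F)$ be a homomorphism such that $\mathrm{Inn}(F)$ is a minimal normal subgroup of $\varphi(E)$ and $P$ acts rigidly on $F$. Given $\varphi|_P$ and the coset $\mathrm{Inn}(F)\varphi(x)$, a solvable coset containing $\varphi(x)$ can be guessed with $w(F)$ bits.

**Proposition 8.**

(a) *With the oracle, a solvable coset in $\mathrm{Sym}(b)$ containing $x$ can be guessed with $\log b$ bits.*

(b) *The group $E$ has a normal series with small or semisimple factors such that the intersection of any term with $P$ can be guessed with $\log b$ bits, without the oracle.*

### 5.1. One wreath layer

Consider a homomorphism of $E$ into $\Gamma\wr\mathrm{Sym}(s)$ whose restriction to $P$ is known. Here $\Gamma$ is a symmetric or general linear group, and $P$ is assumed transitive on the $s$ *sites*. In this subsection we identify $P$, $E$ and $x$ with their images.

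For $P\le E'\le E$, let $J(E')$ be the *site group*, which the stabilizer of site 1 induces on that site. Choose coordinates using a transversal in $P$. Then $E'\le J(E')\wr\mathrm{Sym}(s)$ for every such $E'$.

**Lemma 9.** *Suppose that for every such $E'$, a $\beta$-envelope of $(J(P),J(E'))$ can be guessed with $\log\beta$ bits. Suppose also that the permutation of the sites induced by $x$ is known. Then, with the oracle, a solvable coset containing $x$ can be guessed with $s\log\beta$ bits.*

*Proof.* Guess an envelope $(\tilde T,\hat J)$ for $E$, and guess each coordinate of $x$ modulo $\tilde T$. If $\tilde T=1$, we are done. Otherwise map $E$ to $\mathrm{Aut}(T)\wr\mathrm{Sym}(s)$, and let $K$ be the kernel of $E$ on the sites.

*Suppose $K$ has nontrivial image.* The solvable residual $F$ of this image is subdirect in $T^s$. So $F$ is a product of strips, which $P$ permutes transitively. We show how to guess $F$.

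Guess the support of the strip through site 1. Compute an unrefinable chain of $P$-blocks $\{1\}=I_0\subset I_1\subset\cdots$ ending at this support, and put $r_j=|I_{j+1}|/|I_j|$.

Suppose the projection $D_j\cong T$ of $F$ to $I_j$ is known. Choose $p\in P$ such that $I_j^p\subset I_{j+1}$ and $I_j^p\ne I_j$. The strip defines an isomorphism $D_j\to D_j^p$. This isomorphism commutes with $P_{I_j}\cap P_{I_j^p}$, which has index at most $r_j$ in $P_{I_j}$. By Lemma 2 it can be guessed with $r_j\log\beta$ bits.

The group $P_{I_{j+1}}$ is primitive on the translates of $I_j$ in $I_{j+1}$. So the conjugates of this isomorphism connect all these translates and determine $D_{j+1}$. Since $\sum r_j\le s$, we obtain $F$ within the budget.

The image of $x$ normalizes $F$ and is known modulo $T^s$. As $N_{T^s}(F)=F$, it is known modulo $F$. The oracle places it in a coset of a solvable subgroup of $F$. The preimage of that coset in $\tilde T^sx$ is the required solvable coset.

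*Suppose $K$ has trivial image.* Then $K$ induces a group of order $\beta^{O(1)}$ on each site. Pass to $E'=\langle P,x\rangle$. Guess its envelope $(\tilde T',\hat J')$ and the coordinates of $x$ modulo $\tilde T'$.

If $\tilde T'=1$, or if $K\cap E'$ acts nontrivially on $T'$, then $|\hat J'|\le\beta^{O(1)}$. In that case we guess $x$ outright.

Otherwise, let $U$ be the group induced by $E'$ on the sites. This group is known. The action on $T'$ at site 1 factors through the stabilizer $U_1$. It is therefore the action of $U_1$ on one of its at most $s$ nonabelian chief factors. Guess this factor, and use Lemma 2 to guess its identification with $T'$. This determines the image in $\mathrm{Aut}(T')$ of every coordinate of $x$. So $x$ is known modulo the abelian group $Z(\tilde T')^s$. ∎

### 5.2. Proof of Proposition 8

We guess which of three types occurs. In each type, $E$ permutes a set $\Lambda$ of size $s\le\log b$.

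**Type A: $P$ and $E$ have the same abelian socle $V$.** The stabilizers $P_0\le E_0$ of zero have the same orbits on $V$. Choose an $E_0$-invariant decomposition $V=V_1\oplus\dots\oplus V_s$ with $s$ maximal. Let $\Lambda$ be the set of summands.

A spanning set $O$ determines a unique finest direct decomposition whose summands cover $O$. The summands are the spans of the connected components of its linear matroid. For $0\ne v\in V_1$, the orbit $O=v^{P_0}=v^{E_0}$ gives our decomposition, by the maximality of $s$. So it suffices to guess $v$.

The site groups of $P_0$ and $E_0$ have the same orbits on $V_1$, and the latter is primitive. The same matroid argument shows that the former is primitive too. Hence Proposition 6 applies to all intermediate site groups.

**Type N: $P$ and $E$ have the same nonabelian socle $T^s$.** Let $\Lambda$ be the set of simple factors. Here $b\ge\mu(T)^{s/2}$.

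**Type X: the socles differ.** Guess the decomposition in (Q1) using Lemma 1, and let $\Lambda$ be the set of coordinates.

*The action on $\Lambda$.* Outside the diagonal cases of type N, the domain is a Cartesian power indexed by $\Lambda$. Every subset of $\Lambda$ is the set of coordinates in which some two points differ. Hence $P$ and $E$ have the same orbits on subsets of $\Lambda$.

In the diagonal cases, a point stabilizer in the socle is a product of strips of some length $a\ge2$. The previous argument then applies to the set of their supports. On each support, $P$ induces a primitive group unless $a=2$.

Two points also define a partition of each support. Two factors lie in the same part if the socle stabilizers of the two points have the same projection to the product of these factors. Every bipartition of one support arises in this way, with trivial partitions on the other supports.

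Choose an unrefinable chain of $E$-invariant partitions $\{\Lambda\}=\Pi_0,\Pi_1,\dots,\Pi_t$ into parts of equal size, ending in singletons. In the diagonal cases, let it pass through the supports. Put $s_j=|\Pi_j|$, so that $\sum s_j\le2s$. The chain can be guessed with $s$ bits, by specifying one block of each partition as a subset of the next.

At step $j$, regard the parts of $\Pi_j$ as sites. Each has $m=s_{j+1}/s_j$ points, namely the parts of $\Pi_{j+1}$ inside it. Let $P_1\le J$ be the site groups of $P$ and $E$.

Suppose $m\ge m_0$. Then $J$ is primitive, and by the preceding paragraphs $P_1$ and $J$ have the same orbits on subsets of size different from $m/2$. By (Q2), either $P_1=J$, or $J\ge\mathrm{Alt}(m)$ and $P_1$ is 2-homogeneous. In both cases $P_1$ is primitive. Applying (Q2) again, every intermediate site group either contains $\mathrm{Alt}(m)$, or equals $P_1$ and has order at most $2^m$.

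So $2^m$-envelopes are available when $m\ge m_0$. They are trivially available when $m<m_0$.

*Proof of (a).* Suppose $x$ is known on $\Pi_j$. Lemma 9 places its action on $\Pi_{j+1}$ in a solvable coset, using $O(s_{j+1})$ bits. By (Q5), another $O(s_{j+1})$ bits determine this action exactly. So we learn $x$ on $\Lambda$ with $O(s)$ bits in total. We finish according to the type.

In type A, apply Proposition 6 and Lemma 9, with $\beta=|V_1|$, to the linear part of $x$. Extend the resulting coset by the translations.

In type N with $T$ small, guess the automorphism of $T^s$ induced by $x$. If $T$ is large, guess its outer class, and apply the oracle to the one or two minimal normal subgroups of $E$. Rigidity holds because $P$ contains the socle and has at most two orbits on its factors. A permutation normalizing the transitive socle is determined by the automorphism it induces and the image of one point. So guessing one more point gives a solvable coset containing $x$.

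In type X with $|\Delta|<m_0$, guess all coordinates of $x$. In the remaining instances of case 2 of (Q1), guess their signs and apply the oracle to $\mathrm{Alt}(\Delta)^s$.

In case 3 of (Q1), construct $\mathrm{Soc}(J)$ in its standard action. It has order $|\Delta|^{O(1)}$. Identify the standard domain with $\Delta$ by guessing the images of two generators of $\mathrm{Soc}(P_1)$ and of one point. Then guess each coordinate of $x$ in the normalizer of $\mathrm{Soc}(J)$.

*Proof of (b).* Start with the kernels of $E$ on the $\Pi_j$, and add the socle in types A and N.

A normal series of a site group refines the corresponding wreath layer: take the elements of the kernel all of whose coordinates lie in a given term. If the factors of the site series are small or semisimple, so are the new factors. Indeed, each is a subdirect product of normal subgroups of one such factor. The intersection of a new term with $P$ is determined by the intersection of the site term with $P_1$.

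For the steps on $\Lambda$, use any chief series if $m<m_0$, a computed chief series if $J=P_1$, and $1<\mathrm{Alt}(m)\le J$ otherwise. The kernel on $\Lambda$ is treated as follows.

- In type A, use Lemma 7.
- In type N, the kernel is solvable modulo the socle.
- In type X, the site group is small or contains $\mathrm{Alt}(\Delta)$. ∎

## 6. Proof of Proposition 3

Let $G<H\le G^{(2)}$.

### 6.1. The element to be certified

Order the $G$-orbits of internal nodes by depth, and take the successive kernels of $H$ on their sets of children. Refine each layer by Proposition 8(b), exactly as in its proof. This gives a normal series of $H$ with small or semisimple factors. The intersection of any term with $G$ can be guessed with $\log n$ bits.

Let $C$ be the largest term contained in $G$. The advice at the root specifies $C$. From it, the decoder computes a Sylow 2-subgroup $Q$ of $C$, the same one at every node.

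The next term of the series is not contained in $G$. So we can choose $h\in H\setminus G$ in one of two ways.

- **Small case.** The normal closure of $hC$ in $H/C$ is small. Put $y_1=y_2=h$.
- **Large case.** A semisimple normal subgroup of $H/C$ has a large simple factor $S$, and $hC\in\mathcal K(S)$. Choose $y_1,y_2$ whose images generate $S$.

In the large case we have used the fact that $\mathcal K(S)$ generates $S$. In both cases, the Frattini argument lets us change $h$ within $hC$ so that **$h$ normalizes $Q$**.

The advice at each node $u$ specifies $u^{y_1}$ and $u^{y_2}$, given the corresponding images of its parent. This costs $O(\log n)$ bits per branch.

### 6.2. Groups attached to a node

Fix an internal node $u$ other than the root, and put $v=u^h$. Choose $g_i\in G$ with $u^{g_i}=u^{y_i}$, and define
$$G^*=\langle G_u,C,g_1,g_2\rangle,\qquad B=u^{G^*}.$$
Let $\bar B$ be the set of $C$-orbits on $B$, and let $\bar u=u^C$. The decoder knows all these objects.

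Let $A$ be the subgroup generated by $C$ and the $G^*$-conjugates of $y_1$ and $y_2$. Put $H^*=G^*A$. The decoder does not know $A$ or $H^*$.

The set $B$ is a block for $G$, hence for $H$, so $y_1$ and $y_2$ stabilize it. Thus $G^*$ and $H^*$ are 2-equivalent on $B$ and on $\bar B$. The block $u^A$ is stabilized by $G_u$, $C$, $g_1$ and $g_2$. So $A$ is transitive on $B$, and $H^*=AH^*_u$.

In the small case, $A/C$ is small. In the large case, $A/C\cong S^\ell$ for some $\ell$, and $G^*$ permutes the simple factors transitively.

**Lemma 10.** *In the large case, suppose $|\bar B|>1$. Let $N\cong S^\ell$ be the group induced by $A$ on $\bar B$. Then one of the following holds.*

(a) *The group induced by $G^*$ on $\bar B$ contains $N$.*

(b) *$\bar B=\Delta^\ell$ and $N=\mathrm{Alt}(\Delta)^\ell$ in product action, and $G^*$ is primitive on $\bar B$.*

*In both cases, the group induced by $G^*$ on $\bar B$ has a transitive minimal normal subgroup.*

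*Proof.* Work with the groups induced on $\bar B$, and take a maximal block system. The transitive minimal normal subgroup $N$ of $H^*$ acts faithfully on this system.

Suppose first that $G^*$ induces on the system a group containing $N$. Let $K$ be the kernel of $H^*$ on the system. It centralizes $N$ and is intransitive, so $|K|<|\bar B|\le|N|$. The group $G^*\cap(N\times K)$ projects onto $N$. It cannot embed in $K$, so it meets $N$ nontrivially. The intersection is normal in $N$ and $G^*$-invariant, hence equal to $N$. This is (a).

Otherwise the socles on the system differ. By Lemma 1, the system is $\Delta^\ell$ with $N=\mathrm{Alt}(\Delta)^\ell$, and the coordinate group $P_1$ of $G^*$ does not contain $\mathrm{Alt}(\Delta)$. Put $m=|\Delta|$. We must show that the blocks are singletons.

Suppose a block $\Gamma$ has more than one point. Then $N_\Gamma=\mathrm{Alt}(m-1)^\ell$ is a minimal normal subgroup of $H^*_\Gamma$ and is transitive on $\Gamma$. Take a maximal block system of $\Gamma$.

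The group $G^*_\Gamma$ cannot induce all of $N_\Gamma$ on this system. If it did, it would induce all inner automorphisms of a factor $\mathrm{Alt}(m-1)$, and $P_1$ would contain $\mathrm{Alt}(\Delta)$. So Lemma 1 applies again, and the stabilizer in $N$ of a smaller block is $\mathrm{Alt}(m-2)^\ell$.

The translates of this smaller block therefore correspond to $\ell$-tuples of ordered pairs of distinct letters. Apply 2-equivalence to pairs of tuples that differ only in the first coordinate and have disjoint entries there. It follows that $P_1$ is 4-transitive, a contradiction. ∎

Call $u$ *covered* if case (a) of Lemma 10 holds at $u$.

**Lemma 11.** *With $O(\log n)$ bits per branch, the decoder can determine the action of $h$ on $\bar B$ at every covered node.*

*Proof.* A permutation group has at most two transitive minimal normal subgroups. So at each node, $O(1)$ bits say whether it is covered and, if so, specify $N$.

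At the first covered node $u_0$ on a branch, guess the action of $h$. It lies in $\mathcal K(S)$ for one simple factor of $N$, so it has $n^{O(1)}$ possibilities.

Let $u$ be a later covered node. Passing to ancestors maps $\bar B(u)$ equivariantly into $\bar B(u_0)$. The group $N$ at $u$ acts nontrivially on the image, because $S$ moves $\bar u_0$. Being minimal normal, it acts faithfully there. So the known action of $h$ on the image determines its action on $\bar B(u)$. ∎

**Lemma 12.** *Let $F=T^s$ with $T$ large, and let $\varphi_0:G_u\to\mathrm{Aut}(F)$ be a rigid action. Consider the homomorphisms $\psi:G^*\to\mathrm{Aut}(F)$ such that $\psi$ extends $\varphi_0$, $\psi(C)=1$, and $\mathrm{Inn}(F)$ is a minimal normal subgroup of $\psi(G^*)$. There are at most $2|\Xi(F)|^2$ of them, and they can be listed in polynomial time.*

*Proof.* Fix a chief series of $G^*$. Each $\psi$ comes from a chief factor, determined by $\ker\psi$, and a $G_u$-isomorphism of that factor with $F$. By Lemma 2 we can list them all, and it suffices to show that at most two kernels occur.

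Suppose $\psi_1$ and $\psi_2$ have different kernels. Neither kernel contains the other. Otherwise $T^s$ would be a section of $\mathrm{Out}(T)\wr\mathrm{Sym}(s)$, hence of $\mathrm{Sym}(s)$, although $2^s\nmid s!$. Identifying $F$ with $\mathrm{Inn}(F)$, we obtain
$$(\psi_1,\psi_2)(G^*)\ge F\times F,\qquad \psi_1=\psi_2\ \text{ on }G_uC.\tag{5}$$

*Small case.* The group $G'=\{g\in G^*:\psi_1(g)\in F\psi_2(g)\}$ acts on $F$ by $z\mapsto\psi_1(g)^{-1}z\psi_2(g)$. By (5), the image has the transitive normal subgroup $F\times F$, and $G_uC$ fixes the point $1$.

A primitive quotient of this action has socle a power of $T$. It is the action on the translates of a block $B_1$ inside a block $B_2$, where $u^C\subseteq B_1\subset B_2\subseteq B$. On these translates, $A_{B_2}$ induces a small transitive normal subgroup of the 2-equivalent group induced by $H^*_{B_2}$. This contradicts Lemma 1(c). So only one kernel occurs.

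*Large case.* If $|\bar B|=1$, then $G^*=G_uC$ and there is nothing to prove. Otherwise, the kernel of $G^*$ on $\bar B$ lies in $G_uC$. By (5), its image under $(\psi_1,\psi_2)$ is diagonal and normalized by $F\times1$, hence trivial. So if several kernels occur, every $\psi$ factors through the action on $\bar B$.

By Lemma 10, the induced group has a transitive minimal normal subgroup $N_0$. If $\psi(N_0)\ne1$, then $\ker\psi$ is the centralizer of $N_0$. If two of the maps both kill $N_0$, then they agree on $N_0$ and on a point stabilizer, so they are equal. Hence at most two kernels occur. ∎

### 6.3. The decoder

At the root the decoder returns the identity. At any other internal node $u$, it chooses $g\in G$ with $u^g=v$. Then $g\in G^*$, and $x=hg^{-1}$ lies in $H^*_u$.

Let $P$ and $E$ be the groups induced on $\mathrm{ch}(u)$ by $G_u$ and $H^*_u$. They are primitive and 2-equivalent. The decoder applies Proposition 8(a) to the action of $x$ and multiplies the resulting coset by $g$. This uses $O(\log|\mathrm{ch}(u)|)$ bits.

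It remains to implement the oracle. Regard its homomorphism as $\varphi:H^*_u\to\mathrm{Aut}(F)$, known on $G_u$. Every nontrivial normal subgroup of $\varphi(H^*_u)$ contains $\mathrm{Inn}(F)$. We may replace $g$ by any other known element of $G$ that sends $u$ to $v$, since this changes $\varphi(x)$ by a known factor. There are three cases.

**Case 1: $\varphi(C_u)\ne1$.** Let $\Sigma_u$ be the union of the sets $\mathrm{ch}(a)$ over the proper ancestors $a$ of $u$. Let $Y_u$ be the pointwise stabilizer of $\Sigma_u$ in $C$. It is obtained from $C$ by taking successive kernels, so it is subnormal in $C$. It is also normal in $H^*_u$.

*Suppose $\varphi(Y_u)\ne1$.* By subnormality,
$$Q_1=Q\cap Y_u\qquad\text{and}\qquad Q_2=(Q\cap Y_v)^{g^{-1}}$$
are Sylow 2-subgroups of $Y_u$. Since $h$ normalizes $Q$, we have $Q_1^x=Q_2$.

The groups $\varphi(Q_i)\cap\mathrm{Inn}(F)$ are known Sylow 2-subgroups of $\mathrm{Inn}(F)$, and $\varphi(x)$ conjugates the first to the second. The elements of $\mathrm{Inn}(F)\varphi(x)$ that do so form a coset of a Sylow 2-normalizer in $\mathrm{Inn}(F)$. This normalizer is solvable by the odd order theorem. Return this coset.

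*Suppose $\varphi(Y_u)=1$.* Then $\varphi|_{C_u}$ factors through the group $\bar C$ induced by $C_u$ on $\Sigma_u$. Let $\bar K\trianglelefteq\bar C$ be its kernel.

The decoder's outputs at the ancestors of $u$ give a solvable coset containing the action of $x$ on $\Sigma_u$. Compute the subcoset that normalizes both $\bar C$ and $\bar K$. It still contains the action of $x$. It induces a solvable coset of automorphisms of $\bar C/\bar K\cong\varphi(C_u)$. Restricting to the socle $\mathrm{Inn}(F)$ gives a solvable coset containing $\varphi(x)$.

**Case 2: $\varphi(A_u)=1$.** Since $H^*=AH^*_u$, the map $\varphi$ extends to $H^*$ with $A$ in its kernel. Since $H^*=G^*A$, its restriction $\psi$ to $G^*$ has the same image. So $\psi$ is one of the maps in Lemma 12, and we can guess it with $w(F)$ bits. As $h\in A$, we have $\varphi(x)=\psi(g)^{-1}$.

**Case 3: $\varphi(C_u)=1$ and $\varphi(A_u)\ne1$.** Now $F$ is a section of $A/C$, so we are in the large case. By Lemma 10 there are three possibilities.

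*Suppose $|\bar B|=1$.* Choose $g\in C$. The group $A_u/C_u\cong A/C\cong S^\ell$ is minimal normal in $H^*_u/C_u$, so $\varphi$ maps it isomorphically onto $\mathrm{Inn}(F)$. Also $x\in A_u$ and $xC=hC$. Thus $\varphi(x)$ is conjugation by an element of $\mathcal K(T_i)$, for some simple factor $T_i$ of $F$. Guess this element.

*Suppose $u$ is covered.* By Lemma 11, we can find $g\in G^*$ that acts on $\bar B$ as $h$ does. Multiplying by an element of $C$, we arrange that $u^g=v$. Then $x$ is trivial on $\bar B$. Since $A/C$ acts faithfully there, $[x,A]\le C$. Hence $\varphi(x)$ centralizes $\varphi(A_u)\ge\mathrm{Inn}(F)$, and so $\varphi(x)=1$.

*Suppose Lemma 10(b) holds.* Put $m=|\Delta|$. The group $A_u/C_u\cong N_{\bar u}=\mathrm{Alt}(m-1)^\ell$ is minimal normal in $H^*_u/C_u$. So $\varphi$ induces an $H^*_u$-isomorphism $N_{\bar u}\to F$, and $w(F)=\ell\log(m-1)$.

The Hamming graph on $\bar B$ is one of at most $2^\ell$ orbitals of $G^*$. Guess it, which determines $N$. Guess the action of $h$, which is a 3-cycle in one factor of $N$. We now know how $x$ acts on $N_{\bar u}$. Finally, guess the isomorphism $N_{\bar u}\to F$ by Lemma 2. This determines $\varphi(x)$ with $O(w(F))$ bits.

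This implements the oracle in every case. Along any branch, the advice consists of:

- $O(\log n)$ bits for $C$;
- $O(\log n)$ bits for the images under $y_1$ and $y_2$;
- $O(\log n)$ bits for Lemma 11;
- $O(\log|\mathrm{ch}(u)|)$ bits at each node $u$.

The total is $O(\log n)$, so $h\in H\setminus G$ has a certificate. On arbitrary advice, the decoder runs with a polynomial time limit and fails unless its output is a solvable coset of the required bijections. This proves Proposition 3, and with it the Theorem. ∎

## References

[Ba] L. Babai, Graph isomorphism in quasipolynomial time, STOC 2016, 684–697.

[BPS] R. Baddeley, C. Praeger, C. Schneider, Transitive simple subgroups of wreath products in product action, *J. Aust. Math. Soc.* 77 (2004).

[Ca] P. Cameron, Regular orbits of permutation groups on the power set, *Discrete Math.* 62 (1986).

[Di] J. Dixon, The Fitting subgroup of a linear solvable group, *J. Aust. Math. Soc.* 7 (1967).

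[EP] S. Evdokimov, I. Ponomarenko, Two-closure of odd permutation group in polynomial time, *Discrete Math.* 235 (2001).

[HJ] M. Hajiaghayi, M. JafariRaviz, Deterministic $n^{O(\log n)}$ graph isomorphism algorithm via inherited decompositions, arXiv:2611.01399.

[HLM] Z. Halasi, M. Liebeck, A. Maróti, Base sizes of primitive groups: bounds with explicit constants, *J. Algebra* 521 (2019).

[K1] W. Kantor, Sylow's theorem in polynomial time, *J. Comput. System Sci.* 30 (1985).

[K2] W. Kantor, Finding Sylow normalizers in polynomial time, *J. Algorithms* 11 (1990).

[KL] W. Kantor, E. Luks, Computing in quotient groups, STOC 1990.

[LM] E. Luks, T. Miyazaki, Polynomial-time normalizers, *Discrete Math. Theor. Comput. Sci.* 13:4 (2011).

[LPS] M. Liebeck, C. Praeger, J. Saxl, On the 2-closures of finite permutation groups, *J. London Math. Soc.* 37 (1988).

[LS] M. Liebeck, A. Shalev, Bases of primitive linear groups, *J. Algebra* 252 (2002).

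[Lu] E. Luks, Isomorphism of graphs of bounded valence can be tested in polynomial time, *J. Comput. System Sci.* 25 (1982).

[Pa] P. Pálfy, A polynomial bound for the orders of primitive solvable groups, *J. Algebra* 77 (1982).

[Po] I. Ponomarenko, Graph isomorphism problem and 2-closed permutation groups, *Appl. Algebra Engrg. Comm. Comput.* 5 (1994).

[PS] C. Praeger, J. Saxl, Closures of finite primitive permutation groups, *Bull. London Math. Soc.* 24 (1992).

[PSV] I. Ponomarenko, S. Skresanov, A. Vasil'ev, Closures of permutation groups with restricted nonabelian composition factors, arXiv:2406.03780.

[PV1] I. Ponomarenko, A. Vasil'ev, Two-closure of supersolvable permutation group in polynomial time, arXiv:1912.10217.

[PV2] I. Ponomarenko, A. Vasil'ev, On computing the closures of solvable permutation groups, arXiv:2304.02817.

[Ro] L. Rónyai, Computing the structure of finite algebras, *J. Symbolic Comput.* 9 (1990).

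[S1] S. Skresanov, On 2-closures of rank 3 groups, arXiv:2007.14696.

[S2] S. Skresanov, Two-closure of rank 3 groups in polynomial time, arXiv:2202.03746.

[Se] Á. Seress, *Permutation Group Algorithms*, Cambridge University Press, 2003.

[VC] A. Vasil'ev, D. Churikov, 2-Closure of $\frac32$-transitive group in polynomial time, arXiv:1810.12055.

[Wo] T. Wolf, Solvable and nilpotent subgroups of $GL(n,q^m)$, *Canad. J. Math.* 34 (1982).
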